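# Radiation From Slow Collisions of Kinks With Power Law Tails

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction
2. Formalism
3. Approximate solution for two accelerating kinks
4. Kink-kink force for tails of the form $peep$
5. Radiation emitted during the collision
6. Radiation at late times
7. Outgoing velocity
8. Open problems

**Abstract:** We study the slow collision of a kink with its mirror kink when the facing tails are exponential and the outer tails fall off like $x^{-1/n}$. Starting from the field equation, we prove that the leading force is exponential in the separation, but that the outer tails make the collision inelastic at a finite order in the incoming speed $v$. Each kink radiates an energy proportional to $v^{3+2/n}$ and loses a speed proportional to $v^{2+2/n}$. Both coefficients are obtained in closed form. For the $\phi^{10}$ model the energy is $v^5/135$ and the outgoing speed is $v-2v^4/45$, up to higher order terms. In the $\phi^6$ model, by contrast, the loss is known to be smaller than every power of $v$.

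## 1. Introduction

A kink has a power law tail when the vacuum it approaches is massless. Such kinks have been reviewed by Khare and Saxena [1]. When two of these tails face each other, the force was calculated by Manton [2] and by Christov et al. [3]. Much less is known when they point away from the other kink. The basic example is the family with tails of the form $peep$ (power, exponential, exponential, power) of Sec. 4 of [1],

$$V(\phi)=\tfrac12\phi^2(1-\phi^2)^{2n+2}. \tag{1}$$

Open problems 7, 8 and 11 of [1] lead to two questions about it.

1. Is the force between the kinks still exponentially small?
2. Do the outer tails affect a collision, and by how much?

Campos and Mohammadi [4] found numerically that long outer tails favour direct kink-antikink annihilation, and expected that they do not alter the force at large separation. The rigorous work on colliding or interacting kinks that we know of concerns massive vacua [5, 6]. The closest result is Moutinho's [6] for the $\phi^6$ model, the case $n=0$ of Eq. (1): in a slow kink-kink collision, both the change of speed and the radiation are smaller than every power of $v$. For slow collisions in the quartic KdV equation, Martel and Merle [7] proved upper and lower bounds on the inelasticity, with a gap between them.

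Here we answer both questions for slow kink-kink collisions, with the exact leading coefficients. We allow any real $n\ge1$ and any smooth, even, positive function $h$ with $h(0)=1$, and consider

$$\phi_{tt}-\phi_{xx}+V'(\phi)=0,\qquad V=\tfrac12f^2,\qquad f=\phi\,|1-\phi^2|^{n+1}h(\phi). \tag{2}$$

Let $H'=f(H)$ be the kink from $0$ to $1$, normalized by $H(z)\simeq e^z$ as $z\to-\infty$. Its mass is $M=\int_0^1f$. Its outer tail is $H'(z)\simeq bz^{-\ell}$, where

$$\ell=1+\frac1n,\qquad b=(2n)^{-\ell}h(1)^{-1/n}.$$

Define

$$\mathcal C=4b^2\,\pi^{\frac12-2\ell}\,\zeta(2\ell)\,\frac{\Gamma(\ell+1)}{\Gamma(\ell+\frac12)}. \tag{3}$$

**Main result.** *Let $a_0\ge6\ln(1/v)$ and $\gamma_v=(1-v^2)^{-1/2}$. Let $\phi$ be an odd solution of Eq. (2) whose initial data are within $e^{-a_0}$, in $H^1\times L^2$, of those of*

$$H(\gamma_v(x-a_0+vt))-H(\gamma_v(-x-a_0+vt))\quad\text{at }t=0.$$

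*Let $X(t)$ be the largest $x$ with $\phi(t,x)=H(0)$. After a shift of the origin of time, the following hold as $v\to0$, uniformly in $a_0$ and in the data.*

*(a) For bounded $vt$, the momentum of the right kink (see Eq. (17)) changes at the rate $2e^{-2X}(1+o(1))$, and*

$$X(t)=\ln\cosh vt+\ln\big(\sqrt{2/M}/v\big)+o(1).$$

*(b) Uniformly for all $t\ge v^{-3}$, the energy in the region $x>t/20$ is $(\mathcal C+o(1))\,v^{3+2/n}$.*

*(c) The upper and lower limits of $X(t)/t$ as $t\to\infty$ are both*

$$v-\Big(\frac{\mathcal C}{M}+o(1)\Big)v^{2+2/n}.$$

Part (a) is the usual exponential force [8], now justified in the presence of the long tails. The main content is in (b) and (c).

The paper is arranged as follows. In Sec. 2 we turn the field equation into a Dirac equation. In Secs. 3 and 4 we construct an approximate solution, bound its error and prove (a). In Sec. 5 we compute the radiation. In Sec. 6 we show that it escapes, which gives (b). In Sec. 7 we prove (c) and work out the cases $n=1,2$. Sec. 8 lists what remains open.

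## 2. Formalism

Since $\phi$ is odd, we work on $x>0$ with $\phi(t,0)=0$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(0,\infty)$. Implicit constants depend only on $V$ and on fixed cutoff or test functions. We write

$$\langle z\rangle=1+|z|,\qquad L=\ln(1/v),\qquad \sigma=v^{\ell+1/2},\qquad W(\phi)=\int_0^\phi f.$$

Note that $1<\ell\le2$, and that $f$ is odd, of class $C^2$, and convex near $1$. From $H'=f(H)$ we have $H=e^z+O(e^{3z})$ as $z\to-\infty$. As $z\to+\infty$, $f'(H)\simeq-\ell/z$, and each further derivative of $H$ gains a factor $1/z$.

Eq. (2) is globally well posed for the data considered. We calculate with $H^2\times H^1$ perturbations, and the integrated identities extend by density.

### 2.1 Energy and Momentum

Let $\mathcal E=\frac12(\phi_t^2+\phi_x^2+f^2)$ and $j=-\phi_t\phi_x$, with integrals $E$ and $P$ over $x>0$. Then

$$E=M\gamma_v+O(v^6)\ \text{ is constant},\qquad \dot P=\tfrac12\phi_x(t,0)^2\ge0. \tag{4}$$

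The function $W(\phi)$ runs from $0$ to $M$, and $\int|W(\phi)_x|\le E$. It can therefore decrease by at most $O(v^2)$ on any interval. Hence $-o(1)\le\phi\le1+o(1)$ everywhere, $\phi\le H(0)+o(1)$ for $x<X$, and

$$|1-\phi(x)|^{n+2}\lesssim|M-W(\phi(x))|\le\int_x^\infty\mathcal E. \tag{5}$$

### 2.2 An Exact Dirac Equation

Put $m=f'(\phi)$ and

$$\Psi^+=(\phi_t,\ \phi_x-f),\qquad \Psi^-=(\phi_x+f,\ \phi_t).$$

By Eq. (2), both pairs satisfy

$$\partial_t(p,q)=D_m(p,q):=\big((\partial_x+m)q,\ (\partial_x-m)p\big). \tag{6}$$

This is the supersymmetry underlying the Bogomolny bound [9]. For $\Psi_\lambda=\Psi^++\lambda\Psi^-$ one finds

$$\tfrac12|\Psi_\lambda|^2=(1+\lambda^2)\mathcal E-2\lambda j-(1-\lambda^2)W(\phi)_x. \tag{7}$$

For a single kink of velocity $u$, $\Psi_\lambda$ vanishes when $\lambda=\lambda_u:=u/(1+\sqrt{1-u^2})$.

Integrating Eq. (7) gives three facts. First, $E-M=\frac12\|\Psi^+\|^2$, so that $\int|j|\lesssim v$. Second, $\|\Psi_\lambda\|$ does not increase with time if $\lambda\ge0$ is constant. Third,

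$$\sqrt{E^2-P^2}-M=\min_{|\lambda|<1}\frac{\|\Psi_\lambda\|^2}{2(1-\lambda^2)}, \tag{8}$$

and the minimum is attained at some $\lambda=O(v)$.

## 3. Approximate Solution for Two Accelerating Kinks

For a position $a$ and a velocity $u$, set

$$z=x-a,\qquad \bar z=-x-a,\qquad \gamma=(1-u^2)^{-1/2},$$

$$G=\frac2Me^{-2a}=v^2\rho^2,\qquad \mathcal D=u\,\partial_a+G\,\partial_u,\qquad \varepsilon=v^{1/4}\sigma\rho.$$

Thus $\mathcal D$ is the time derivative along Newton's law $M\ddot a=2e^{-2a}$. In this section $|u|\le2v$ and $0<\rho\le2$. Since $a=L+\ln(1/\rho)+O(1)$, we have $a^k\rho\lesssim L^k$ for each fixed $k$.

### 3.1 Deformation of the Kink

As in [6], we need the first order deformation of the kink. Define

$$w(z)=H'(z)\int_0^z\frac1{H'(y)^2}\Big[\int_y^\infty H'^2-\frac M2(H''+H')(y)\,e^{-y}\Big]dy.$$

Differentiation shows that

$$-w''+V''(H)w=H'+\frac M2\big(V''(H)-1\big)e^{-z}. \tag{9}$$

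The square bracket is $O(e^{2y})$ as $y\to-\infty$. Hence, for $i\le2$, $|w^{(i)}|\lesssim\langle z\rangle e^z$ on $z\le0$. On $z\ge0$ we have $|w^{(i)}|\lesssim\langle z\rangle^{2-\ell-i}$, and as $z\to\infty$

$$w^{(i)}=w_\infty^{(i)}+o(z^{2-\ell-i}),\qquad w_\infty=\frac{b\,z^{2-\ell}}{2(2\ell-1)}.$$

This deformation does not decay, so we cut it off at the wavelength $1/v$. Take a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $w_v=\chi(vz)w$ and

$$A(z)=H(\gamma z)+Gw_v,\qquad B(z)=-\gamma uH'(\gamma z)+uG\big[\chi(vz)zH'-2w_v-w_v'\big].$$

The approximate field and its velocity are

$$\Phi=A(z)-A(\bar z),\qquad \Pi=B(z)-B(\bar z).$$

Errors will be measured by the weight

$$Y(z)=\begin{cases}\langle z\rangle^2e^z,&z\le0,\\ \langle z\rangle^{1-\ell},&0<z\le2/v,\\ z^{-\ell},&z>2/v,\end{cases}\qquad \|Y\|\lesssim\min\big(v^{-1/2},v^{\ell-9/4}\big).$$

### 3.2 The Residual

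Let $r_1=\mathcal D\Phi-\Pi$, $r_2=\mathcal D\Pi-\Phi_{xx}+V'(\Phi)$ and $m_0=f'(\Phi)$. With $\chi,\chi',\chi''$ evaluated at $vz$, define

$$\mathcal F=G\big[(\chi-1)H'-2v\chi'w'-v^2\chi''w\big]+(4u^2G-2G^2)w_v.$$

We claim that

$$\|\mathcal F\|\lesssim v\sigma\rho^2,\qquad \|(\partial_x\pm m_0)r_1\|+\|r_1\|_{L^2(|z|<1)}+\|r_2-\mathcal F\|\lesssim v\varepsilon. \tag{10}$$

The first bound follows from those on $w$. Next,

$$\mathcal DA-B=uG\big[\gamma^3zH'(\gamma z)-\chi(vz)zH'(z)\big],$$

and $|m_0|\lesssim\langle z\rangle^{-1}$ for $z>0$. So the terms with $r_1$ are $O\big(|u|G(v^2+v^{\ell-1/2})\big)$, which is $O(v\varepsilon)$.

For $r_2$, use $\mathcal D(uG)=G^2-2u^2G$ to get

$$\mathcal DB=\gamma^2u^2H''(\gamma z)-GH'+(4u^2G-2G^2)w_v+O(v^2GY).$$

For $z>0$ we have $G|w_v|\lesssim v(1-H)$, and $|V'''|\lesssim\langle z\rangle^{\ell-3}$ between $H$ and $A$. Taylor's formula therefore gives

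$$V'(A)=H''(\gamma z)+GV''(H)w_v+O(v^2GY).$$

Together with Eq. (9), this yields

$$\mathcal DB-A''+V'(A)=\big(V''(H(z))-1\big)e^{\bar z}+\mathcal F(z)+O(v^2GY). \tag{11}$$

The same formula holds with $z$ and $\bar z$ exchanged, and $\mathcal F(\bar z)=O(v^2GY(\bar z))$.

It remains to treat the interaction. With $A_1=A(z)$ and $A_2=A(\bar z)$, consider

$$\mathcal N=V'(A_1-A_2)-V'(A_1)+V'(A_2)+\big(V''(A_1)-1\big)A_2-\big(V''(A_2)-1\big)A_1.$$

Since $V$ is even and $V''(0)=1$, $\mathcal N$ and its gradient vanish when either argument vanishes. Hence $|\mathcal N|\lesssim A_1^2A_2^2$.

By Eq. (11), $r_2-\mathcal F$ equals $\mathcal N$, apart from the $O(v^2GY)$ terms and the two differences

$$\big(V''(H(z))-1\big)e^{\bar z}-\big(V''(A_1)-1\big)A_2,\qquad \big(V''(A_2)-1\big)A_1-\big(V''(H(\bar z))-1\big)e^{z}.$$

We now use $A(y)=e^y\big(1+O(e^{2y}+v^2\langle y\rangle)\big)$ for $y\le0$, the bound $|V''(\phi)-1|\lesssim\phi^2$, and $e^{z+\bar z}=e^{-2a}$. They show that $\mathcal N$ and both differences have norm $O(a^3v^2G)$. Since $v^2G(a^3+\|Y\|)\lesssim v^{\ell+7/4}\rho=v\varepsilon$, Eq. (10) follows.

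### 3.3 The Dirac Field of the Approximate Solution

Fix a smooth increasing $\varpi$ with $\varpi(0)=0$ and $\varpi=1$ on $[1,\infty)$. Set

$$\lambda=\lambda_u\ \ (u\ge0),\qquad \lambda=\lambda_u\,\varpi(4x/L)\ \ (u<0). \tag{12}$$

This ensures that $\lambda\ge0$ at $x=0$. Such localization is standard for multi-solitons [10]. Let $\Psi_0$ be $\Psi_\lambda$ formed from $(\Phi,\Pi)$ instead of $(\phi,\phi_t)$. Derivatives in $a$ and $u$ are taken at fixed $\lambda$.

The boosted kink $H(\gamma z)$ contributes to $\Psi_0$ only where $\lambda\ne\lambda_u$. The mirror kink contributes $A'(\bar z)+A(\bar z)\simeq2e^{\bar z}$ to the second component. The deformation contributes $O(GY)$. Thus both $\Psi_0$ and $-\partial_a\Psi_0$ have the form

$$(0,2e^{\bar z})+O\big(v\langle\bar z\rangle^2e^{\bar z}+ve^z\mathbf 1_{x\le L/4}+GY\big), \tag{13}$$

and the error term has norm $O(v^{3/2})$. Since $G\|w_v\|\lesssim v^{\ell-1/2}$, direct differentiation also gives

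$$\|\partial_u\Psi_0+(H',0)\|+\|\varpi\Phi_x-H'\|\lesssim v^{1/2},\qquad \|\Pi\|\lesssim v. \tag{14}$$

Finally,

$$-\int\varpi\,\Pi\,\Phi_x=M\gamma u+O\Big(vG\Big(a^3+\int_1^{2/v}z^{2-2\ell}dz\Big)\Big)=M\gamma u+O(\varepsilon). \tag{15}$$

## 4. Kink-Kink Force for Tails of the Form $peep$

Write $\eta=\phi-\Phi$, $\nu=\phi_t-\Pi$ and $\delta f=f(\phi)-f(\Phi)$, and put

$$N=\|\nu\|+\|\eta_x\|+\|\delta f\|+\|\eta\|_{L^2(0,a)},\qquad R=\Psi_\lambda-\Psi_0. \tag{16}$$

The components of $R$ are $R_p=\nu+\lambda(\eta_x+\delta f)$ and $R_q=\eta_x-\delta f+\lambda\nu$.

Fix a smooth bump $\kappa\ge0$ supported in $[-1,1]$. We determine $u(t)$ and $a(t)$ by

$$M\gamma u=\int\varpi(x)\,j\,dx,\qquad \int\eta\,\kappa(x-a)\,dx=0. \tag{17}$$

The first integral is the momentum of the right kink. The second condition fixes a $C^1$ function $a(t)$ by the implicit function theorem. Initially $u=-v+O(e^{-a_0})$, $a=a_0+O(e^{-a_0})$ and $N\lesssim e^{-a_0}$.

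We work on a time interval on which

$$|u|\le2v,\qquad \rho\le2,\qquad N\le v^{-1/4}\sigma, \tag{18}$$

and we shall improve all three bounds. Note that $|\eta|\lesssim N$ for $z\le0$. For $z\ge0$ we have $|\eta|\lesssim N\langle z\rangle^{1/2}$ and, by Hardy's inequality, $\|\eta/\langle z\rangle\|\lesssim N$.

### 4.1 The Norms $N$ and $\|R\|$ Are Comparable

Put $\tilde q=\eta_x-\delta f$, and write $\delta f=\tilde m\eta$. Choose a large constant $Z$ such that $\tilde m\ge1/2$ for $z\le-Z$, and such that for $z\ge Z$ both $\phi$ and $\Phi$ lie where $f$ is convex. The latter is possible by Eq. (5). For $z\ge Z$ we also have $\Phi_x>0$.

By Eq. (17), $\eta$ vanishes at some point with $|z|\le1$. We integrate $\eta_x-\tilde m\eta=\tilde q$ from that point. The kernel decays exponentially to the left, so

$$\|\eta\|_{H^1(0,a+Z)}\lesssim\|\tilde q\|.$$

On $z>Z$ we use the identity

$$\eta_x\,\delta f=\partial_x\big[W(\phi)-W(\Phi)-f(\Phi)\eta\big]-\Phi_x\big[\delta f-f'(\Phi)\eta\big].$$

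The last bracket is nonnegative by convexity. Therefore

$$\int_{z>Z}\tilde q^2\ge\int_{z>Z}(\eta_x^2+\delta f^2)-C\,\eta(a+Z)^2.$$

Thus $N\lesssim\|\nu\|+\|\tilde q\|\lesssim\|R\|+vN$, and so

$$N\lesssim\|R\|\lesssim N. \tag{19}$$

### 4.2 Equations of Motion

The momentum in Eq. (17) has time derivative $\frac12\int\varpi'(\phi_t^2+\phi_x^2-f^2)$. On $0\le x\le1$ we have $\Phi=2e^{-a}\sinh x+O(v^2ae^{-a})$ in $C^1$, and $\Pi=O(ve^{-a})$. So this derivative is $2e^{-2a}+O(v(N+\varepsilon))$. Differentiating the second condition in Eq. (17) and using Eq. (10), we obtain altogether

$$|\dot u-G|\lesssim v(N+\varepsilon),\qquad |\dot a-u|\lesssim N+\varepsilon. \tag{20}$$

Put $s=vt$ and $U=u/v$. By Eq. (13), $\Psi^+=(-uH',2e^{\bar z})+o(v)$ in $L^2$. The identity $E-M=\frac12\|\Psi^+\|^2$ and Eq. (20) then give

$$U^2+\rho^2=1+o(1),\qquad \frac{dU}{ds}=\rho^2+o(1),\qquad \frac{d\ln\rho}{ds}=-U+o(1). \tag{21}$$

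This improves the first two bounds in Eq. (18).

While $U\le-1/2$, $\ln\rho$ increases at a rate of at least $1/3$. Next, $U$ crosses $[-1/2,1/2]$ once, in a bounded $s$ interval. After that, $\ln\rho$ decreases at a rate of at least $1/3$.

We measure time from the zero of $u$, or from the end of the interval if $u$ has not yet vanished. Then

$$\rho\lesssim e^{-|s|/3}, \tag{22}$$

and the initial value of $|s|$ is at most $3a_0+O(1)$.

### 4.3 Size of the Remainder

Let $\mathsf S$ exchange the two components. With the variable $\lambda$ of Eq. (12),

$$\partial_t\Psi_\lambda=D_m\Psi_\lambda+(\lambda_t-\lambda_x\mathsf S)\Psi^-.$$

The field $\Psi_0$ satisfies the same equation with $m_0$ in place of $m$, plus the terms

$$\big(r_2+\lambda(\partial_x+m_0)r_1,\ (\partial_x-m_0)r_1+\lambda r_2\big)+(\dot a-u)\partial_a\Psi_0+(\dot u-G)\partial_u\Psi_0.$$

We have $|\lambda_t|\lesssim v^2$ and $|\lambda_x|\lesssim vL^{-1}\mathbf 1_{u<0}$. Moreover,

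$$|m-m_0|\lesssim\begin{cases}(e^z+N)|\eta|,&z\le0,\\ \langle z\rangle^{\ell-2}|\eta|,&0\le z\le2/v,\\ |\eta|,&z\ge2/v.\end{cases}$$

The middle bound uses $|\eta|\ll1-\Phi$, which follows from Eq. (18). With Eq. (13) and Hardy's inequality we get $\|(m-m_0)\Psi_0\|\lesssim v^{3/2}N$.

Subtracting the two equations and using Eq. (10) gives

$$R_t=D_mR-(\mathcal F,0)-(\dot a-u)\partial_a\Psi_0-(\dot u-G)\partial_u\Psi_0+\mathcal R, \tag{23}$$

$$\|\mathcal R\|\lesssim\big(vL^{-1}\mathbf 1_{u<0}+v^{3/2}\big)N+v\varepsilon.$$

We take the scalar product with $R$. The Dirac term gives $-R_pR_q|_{x=0}=-\lambda\eta_x^2|_{x=0}\le0$.

The two modulation terms are nearly orthogonal to $R$. For the first, $\eta(0)=0$ implies $\int e^{-x}(\eta_x-\eta)=0$. Since $|\delta f-\eta|\lesssim(\Phi^2+\eta^2)|\eta|$, it follows that $|\langle e^{-x},R_q\rangle|\lesssim vN$. Eq. (13) then gives

$$|\langle\partial_a\Psi_0,R\rangle|\lesssim v^{3/2}N.$$

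For the second, expand the momentum in Eq. (17) and use Eqs. (14) and (15). This gives $|\langle H',\nu\rangle|\lesssim v^{1/2}N+\varepsilon$, and hence

$$|\langle\partial_u\Psi_0,R\rangle|\lesssim v^{1/2}N+\varepsilon.$$

For $I=\|R\|^2/(2\sigma^2)$ we conclude from Eqs. (19) and (20) that

$$\frac{dI}{ds}\le-\frac{\langle\mathcal F,R_p\rangle}{v\sigma^2}+C\big(L^{-1}\mathbf 1_{s<0}+v^{1/2}\big)I+Cv^{1/4}\rho\,(1+I). \tag{24}$$

The first term on the right is $O(\rho(1+I))$. Initially $I\lesssim e^{-2a_0}\sigma^{-2}$, and the Gronwall factor up to $s=L^2$ is at most $Ce^{o(1)a_0}$. With Eq. (22), Gronwall's inequality gives

$$I(s)\lesssim\min(1,e^{s/3})+o(1),\qquad s\le L^2. \tag{25}$$

This improves the last bound in Eq. (18). By continuity, $u$ does reach zero, and all the estimates hold up to

$$T_1=L^2/v.$$

By Eq. (21), $(U,\rho)\to(\tanh s,\operatorname{sech}s)$ locally uniformly. Also $X=a+o(1)$. With Eq. (20), this proves (a).

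## 5. Radiation Emitted During the Collision

Put $y=vx$ and $\tilde R(s,y)=v^{-\ell-1}R(t,x)$, so that $\|\tilde R\|^2=2I$. For bounded $s$ we have $va\to0$. Hence $m/v\to-\ell/y$ locally uniformly in $y>0$. Further, $v^{-\ell-2}\mathcal F$ converges in $L^2(dy)$ to

$$F=g''\chi w_\infty+g\Big[\Big(-\partial_y^2+\frac{\ell(\ell+1)}{y^2}\Big)(\chi w_\infty)-by^{-\ell}\Big],\qquad g(s)=\operatorname{sech}^2s.$$

Here we used $-w_\infty''+\ell(\ell+1)y^{-2}w_\infty=by^{-\ell}$.

By Eqs. (13), (14) and (20), the last three terms of Eq. (23) tend to zero after rescaling, in $L^2$ away from $y=0$. In particular, $\tilde R$ is equicontinuous in $s$ as a distribution. Along a subsequence, it therefore converges weakly for every $s$ to a solution of

$$p_s=\Big(\partial_y-\frac\ell y\Big)q-F,\qquad q_s=\Big(\partial_y+\frac\ell y\Big)p. \tag{26}$$

By Eq. (25), the norm of this solution is bounded and tends to zero as $s\to-\infty$.

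### 5.1 Solution by Hankel Transform

The kernels $e_k^\pm(y)=\sqrt{ky}\,J_{\ell\pm1/2}(ky)$ define unitary maps of $L^2(0,\infty)$ [11]. They satisfy

$$(\partial_y+\ell/y)e_k^+=ke_k^-,\qquad (\partial_y-\ell/y)e_k^-=-ke_k^+.$$

Smooth wave packets of these kernels are $O(y^\ell)$ at the origin. Cutting them off at $y\sim\delta$ produces an error $O(\delta^{\ell-1/2})$, so they are admissible test functions in Eq. (26).

Transform $p$ and $F$ with $e^+_k$, and $q$ with $e^-_k$. Then $\mathcal Z=\hat p+i\hat q$ obeys

$$\mathcal Z_s=ik\mathcal Z-\hat F.$$

This determines the limit uniquely, so the whole family converges. Integration by parts gives

$$\hat F=(g''+k^2g)\int_0^\infty\chi w_\infty e_k^+\,dy-g\,d(k),\qquad d(k)=b\int_0^\infty y^{-\ell}e_k^+\,dy=\frac{b\,k^{\ell-1}}{2^{\ell-1/2}\,\Gamma(\ell+\frac12)}.$$

The last integral follows from $(t^{1/2-\ell}J_{\ell-1/2})'=-t^{1/2-\ell}J_{\ell+1/2}$.

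The term containing $\chi$ vanishes upon integration against $e^{-iks}$. Hence, as $s\to\infty$,

$$e^{-iks}\mathcal Z\to\mathcal Z_\infty(k)=d(k)\int_{\mathbb R}e^{-iks}\operatorname{sech}^2s\,ds=d(k)\,\frac{\pi k}{\sinh(\pi k/2)}.$$

We now use

$$\int_0^\infty\frac{t^{2\ell}\,dt}{\sinh^2t}=2^{1-2\ell}\,\Gamma(2\ell+1)\,\zeta(2\ell)$$

and the duplication formula for $\Gamma$. This gives

$$-\int_{\mathbb R}\langle F,p\rangle\,ds=\frac12\int_0^\infty\mathcal Z_\infty^2\,dk=\frac{4b^2\pi^{1-2\ell}\,\Gamma(2\ell+1)\,\zeta(2\ell)}{4^\ell\,\Gamma(\ell+\frac12)^2}=\mathcal C. \tag{27}$$

For large $y$, $e_k^+$ and $e_k^-$ approach $\sqrt{2/\pi}$ times the sine and the cosine of $ky-\pi\ell/2$, respectively. Approximating $\mathcal Z_\infty$ by smooth functions of compact support, we find that, weakly as $s\to\infty$,

$$\frac{q-p}{\sqrt2}(s,s+\xi)\ \rightharpoonup\ \mathcal B(\xi)=-\frac1{\sqrt\pi}\int_0^\infty\mathcal Z_\infty\sin\Big(k\xi-\frac{\pi\ell}2\Big)dk,\qquad \int_{\mathbb R}\mathcal B^2=2\mathcal C. \tag{28}$$

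### 5.2 Upper Bound for All Later Times

Integrate Eq. (24) from $s=-S$ to $s=L^2$. On $[-S,S]$ the first term converges, being the product of a strongly and a weakly convergent factor. The rest of the interval and $I(-S)$ contribute $O(e^{-S/3})+o(1)$. Letting $v\to0$ and then $S\to\infty$, Eq. (27) gives

$$I(L^2)\le\mathcal C+o(1).$$

At $t=T_1$, Eqs. (13) and (22) give $\|\Psi_0\|=o(\sigma)$. Let $\lambda_1\simeq v/2$ be the value of $\lambda$ at that time. By the monotonicity noted in Sec. 2.2,

$$\tfrac12\|\Psi_{\lambda_1}(t)\|^2\le(\mathcal C+o(1))\,\sigma^2\qquad\text{for all }t\ge T_1. \tag{29}$$

## 6. Radiation at Late Times

Linear theory does not suffice for all times, because the nonlinearity at a massless vacuum eventually matters. We follow the outgoing wave with a test function up to a time $T_2$, and afterwards use a nonlinear virial identity. Define

$$T_*=\sigma^{-2/(2\ell-1)}=v^{-(3n+2)/(n+2)},\qquad T_2=LT_*,\qquad \tau=\min(t,T_*).$$

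For small $v$ we have $T_1<T_*<T_2<v^{-3}$.

### 6.1 Energy Away From the Kink

For $t\ge T_1$ we claim that

$$\int_{|x-X|>r}\mathcal E\lesssim\sigma^2+\langle r\rangle^{1-2\ell},\qquad X(t)\lesssim vt. \tag{30}$$

Let $J(x)=\int_x^\infty\mathcal E$ for $x>X$. By Eqs. (7) and (29),

$$J\lesssim\sigma^2+|M-W(\phi)|\lesssim\sigma^2+|f|^{\frac{n+2}{n+1}}\lesssim\sigma^2+(-J')^{\frac{n+2}{2n+2}}.$$

Integrating this differential inequality gives the bound to the right of $X$. To the left we have $W\lesssim f^2$, and the same argument gives $\int_0^{X-r}\mathcal E\lesssim\sigma^2+e^{-cr}$.

To bound $X$, fix $t$ and consider $\int\min(x,t)\,\mathcal E\,dx$. At time $T_1$ it is $O(L^2+\sigma^2t)$, and its rate of change is at most $\int|j|\lesssim v$. At time $t$ it is at least $\min(X,t)\,[M-W(H(0))]$. This proves Eq. (30).

Consequently, for all $t\ge1/v$ and in the region $x\ge t/40$,

$$\int\mathcal E\lesssim\tau^{1-2\ell},\qquad |1-\phi|\lesssim\tau^{-1/n},\qquad \int|\Psi^+|^2\lesssim\sigma^2. \tag{31}$$

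For $t\le T_1$, the first bound follows from $N\lesssim\sigma$ and the third from $\Psi^+=R+\Psi_0-\lambda\Psi^-$ and Eq. (13). For $t\ge T_1$, they follow from Eqs. (29) and (30). The second bound is Eq. (5).

### 6.2 Propagation up to $T_2$

Put $\alpha=(\phi_x-f+\phi_t)/\sqrt2$ and $\beta=(\phi_x-f-\phi_t)/\sqrt2$. Eq. (6) becomes

$$\alpha_t=\alpha_x+m\beta,\qquad \beta_t=-\beta_x-m\alpha.$$

Fix $\theta\in C_c^\infty(\mathbb R)$, evaluated at $\xi=v(x-t)$, and define

$$Q(t)=v^{-\ell}\int\Big(\beta\,\theta'-\frac{m\,\alpha\,\theta}{2v}\Big)dx.$$

Take $t\ge S/v$ with $S$ large. Using $m_t-m_x=-f''(\sqrt2\beta+f)$, we find

$$\dot Q=\frac{v^{-\ell-1}}2\int\theta\,\big[f''(\sqrt2\beta+f)\alpha-m^2\beta\big]dx.$$

On the support of $\theta$, Eq. (31) gives $|f|\lesssim\tau^{-\ell}$, $|m|\lesssim\tau^{-1}$ and $|f''|\lesssim\tau^{\ell-2}$. Therefore

$$|\dot Q|\lesssim v^\ell\tau^{\ell-2}+\frac1{v\tau^2},\qquad \int_{S/v}^{T_2}|\dot Q|\,dt\lesssim Lv^{n/(n+2)}+\frac1S+\frac L{vT_*}=\frac1S+o(1).$$

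The term of $Q$ containing $\alpha$ is $O(1/S)$. At $t=S/v$, on the support of $\theta$, the norm of $\Psi^+-R$ is $O(\sigma S^{1/2-\ell})+o(\sigma)$. Let $v\to0$ and then $S\to\infty$. By Eq. (28),

$$v^{-\ell}\int\beta(T_2,x)\,\theta'\,dx\to\int\mathcal B\,\theta'\,d\xi.$$

The functions $\theta'$ are dense in $L^2(\mathbb R)$. On the support of $\theta$ at time $T_2$, the norm of $f$ is $O(v^{-1/2}T_*^{-\ell})=o(\sigma)$. The Cauchy-Schwarz inequality thus gives

$$\int_{x>T_2/2}\tfrac14(\phi_x-\phi_t)^2\,dx\ge(\mathcal C-o(1))\,\sigma^2\qquad\text{at }t=T_2. \tag{32}$$

### 6.3 The Radiation Does Not Return

Let $\omega=\omega_0(x/t)$, where $\omega_0$ increases from $0$ to $1$ on $[\delta,2\delta]$, with $\delta=1/40$ or $1/20$. We take $\omega_0'$ to be the fourth power of a smooth bump, so that $|\omega_0''|\lesssim(\omega_0')^{3/4}$.

Put $\psi=1-\phi$. For $t\ge T_2$, Hölder's inequality and Eq. (31) give

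$$\int\omega_x\big(|M-W(\phi)|+|\psi\psi_t|\big)\lesssim\Big(\frac{\sigma^2}t\Big)^{\frac{n+2}{2n+2}}=\sigma^2\Big(\frac{T_*}t\Big)^{\frac{n+2}{2n+2}}=o(\sigma^2). \tag{33}$$

With Eq. (7), it follows that for every $\lambda=O(v)$

$$\int\omega\,\mathcal E=\frac12\int\omega\,|\Psi_\lambda|^2+o(\sigma^2). \tag{34}$$

By Eq. (29), this is at most $(\mathcal C+o(1))\sigma^2$. Since $j\ge\frac12(\phi_x-\phi_t)^2-\mathcal E$, Eq. (32) then implies

$$\int\omega j\ge(\mathcal C-o(1))\,\sigma^2\qquad\text{at }t=T_2.$$

Now consider the Morawetz type functional [12]

$$\mathcal J=\int\omega j-\frac13\int\omega_x\psi\psi_t.$$

On the support of $\omega$ we have $\psi V'(\phi)=-(2n+2+o(1))V$. Hence

$$\dot{\mathcal J}=\int\omega_x\Big[\frac16\psi_t^2+\frac56\psi_x^2+\Big(\frac{2n-1}3+o(1)\Big)V\Big]+\int\Big[\omega_tj-\frac13\omega_{xt}\psi\psi_t+\frac13\omega_{xx}\psi\psi_x\Big].$$

Since $|\omega_t|\le\omega_x/10$, the term $\omega_tj$ is absorbed by the first integral.

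The last two terms are bounded by $Ct^{-2}(\omega_0')^{3/4}|\psi|(|\psi_t|+|\psi_x|)$. We apply Young's inequality with exponents $2$, $2n+2$ and $(2n+2)/n$. It bounds them by a small multiple of $\omega_x(\psi_t^2+\psi_x^2+V)$, plus $Ct^{-2\ell-1}$ on an interval of length $\delta t$.

Therefore $\dot{\mathcal J}\ge-Ct^{-2\ell}$. The total decrease of $\mathcal J$ after $T_2$ is thus $O(T_2^{1-2\ell})=o(\sigma^2)$. With Eq. (33), we obtain for all $t\ge T_2$

$$(\mathcal C-o(1))\,\sigma^2\le\int\omega j\le\int\omega\,\mathcal E\le(\mathcal C+o(1))\,\sigma^2. \tag{35}$$

The two choices of $\delta$ bound the indicator function of $x>t/20$ from above and from below. Since $\sigma^2=v^{3+2/n}$, this proves (b).

## 7. Outgoing Velocity

For $t\ge T_2$, Eq. (29) bounds the minimum in Eq. (8) from above, and Eqs. (34) and (35) bound it from below. Hence

$$\sqrt{E^2-P^2}=M+(\mathcal C+o(1))\,\sigma^2.$$

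The momentum $P$ is increasing and is positive at $T_1$. By Eq. (4), its limit satisfies

$$\frac{P_\infty}E=v-\Big(\frac{\mathcal C}M+o(1)\Big)\frac{\sigma^2}v. \tag{36}$$

To relate this to the kink, fix $v$ and a large time $T$, and consider $\int\min(x,2T)\,\mathcal E\,dx$. Its rate of change is $\int_0^{2T}j$. By finite speed of propagation, the energy in $x>2T$ at times $T_1\le t\le T$ tends to zero as $T\to\infty$. So the integral at time $T$ is $P_\infty T+o(T)$.

By Eq. (30), the same integral equals $EX(T)+O(\sigma^2T+1)$. Therefore all limit points of $X(T)/T$ are $P_\infty/E+O(\sigma^2)$. Since $\sigma^2\ll\sigma^2/v=v^{2+2/n}$, Eq. (36) proves (c).

For the family (1) we have $b=(2n)^{-\ell}$ and $M=1/(2n+4)$. In the two examples below, $E_{\rm rad}$ is the energy in (b) and $v_{\rm out}$ is either limit in (c).

### 7.1 Case I: $n=1$

For the $\phi^{10}$ model, $\ell=2$, $b=1/4$ and $M=1/6$. Thus

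$$E_{\rm rad}=\frac{v^5}{135}+o(v^5),\qquad v_{\rm out}=v-\frac2{45}v^4+o(v^4).$$

The leading term of the energy equals $\frac1{144}\int\dddot X^2\,dt$, evaluated on the limiting trajectory in (a). This is an analogue of Larmor's formula, with the third derivative of the position in place of the second.

### 7.2 Case II: $n=2$

For the $\phi^{14}$ model, $\ell=3/2$, $b=1/8$ and $M=1/8$. Thus

$$E_{\rm rad}=\frac{3\zeta(3)}{64\pi^2}v^4+o(v^4),\qquad v_{\rm out}=v-\frac{3\zeta(3)}{8\pi^2}v^3+o(v^3).$$

In general, the radiated energy depends on the potential only through the exponent and the amplitude of the outer tail. At fixed $v$ and to leading order, neither the kink mass nor the shape of the core enters it.

## 8. Open Problems

1. We have treated only odd kink-kink collisions. In a slow kink-antikink collision the cores overlap, and our expansion ceases to hold.
2. The $o(1)$ terms come from a compactness argument and carry no rate. Finding the next term would help a comparison with simulations, which we have not carried out.
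3. Part (c) locates the upper and lower limits of $X(t)/t$ to the stated accuracy. We have not proved that they coincide.
4. For tails of the form $pppp$, the radiation problem of Sec. 5 should reappear, with the trajectory given by the force of [2, 3]. A proof would need a more accurate description of the field between the kinks.
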